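# The convexity estimate for the $\sigma_k$-quotient and $k$-harmonic mean curvature flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Huisken–Sinestrari convexity estimate for closed embedded hypersurfaces of $\mathbb R^{n+1}$ moving by any of the speeds $(\sigma_k/\sigma_l)^{1/(k-l)}$ or by any $k$-harmonic mean curvature. We obtain its sharp exterior-ball form and show that all curvature-normalized blow-up limits are convex. For a general class of concave speeds we also prove curvature derivative estimates and exterior noncollapsing, and show that tangent flows are round cylinders.

## 1. Introduction

Let $\Gamma\subset\mathbb R^n$, $n\ge3$, be an open convex symmetric cone which contains the positive cone but not $(0,\dots,0,1)$. We call $f:\Gamma\to(0,\infty)$ *admissible* if it is smooth, symmetric, concave and homogeneous of degree one, with $\dot f^i=\partial f/\partial\lambda_i>0$.

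A *flow* is a smooth family of closed connected embedded hypersurfaces $M_t=\partial\Omega_t\subset\mathbb R^{n+1}$, $0\le t<T$, with
$$\partial_tX=-F\nu,\qquad F=f(\lambda),$$
such that $\lambda/F$ stays in a compact symmetric set $K\subset\Gamma\cap\{f=1\}$. Here $\nu$ is the outer normal, and $\lambda_1\le\dots\le\lambda_n$ are the eigenvalues of the second fundamental form $A$, with sum $H$. The condition on $\lambda/F$ is automatic if $f$ vanishes on $\partial\Gamma$ [A1]. This is so for the two standard families, in which $2\le k\le n-1$:

**(a)** $f=(\sigma_k/\sigma_l)^{1/(k-l)}$, $0\le l<k$, on the Gårding cone $\Gamma_k=\{\sigma_1,\dots,\sigma_k>0\}$. This includes $Q_k=\sigma_k/\sigma_{k-1}$.

**(b)** $f=\Big(\sum_{i_1<\dots<i_k}\frac{\beta}{\lambda_{i_1}+\dots+\lambda_{i_k}}+\frac{1-\beta}{H}\Big)^{-1}$, $0<\beta\le1$, on the cone where all the denominators are positive. For $\beta=1$ this is the $k$-harmonic mean.

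The *convexity estimate* is the assertion that $\lambda_1\ge-\varepsilon F-C_\varepsilon$ for every $\varepsilon>0$.

### Previous results

For mean-convex mean curvature flow the estimate is due to Huisken–Sinestrari [HS] and White [W]. Brendle [Bre] proved its exterior-ball form. Andrews–Langford–McCoy extended the estimate to convex speeds and to surfaces [ALM2, ALM3]. For concave speeds a gradient term in the evolution of $\lambda_1$ has the wrong sign, and the best results we know of are these.

* Brendle–Huisken [BH] proved convexity and derivative estimates in the two-convex case. Langford–Lynch [LL] proved cylindrical estimates for general concave speeds, which Langford–McCoy [LM] localized. These imply a convexity estimate only in the two-convex case.
* Lynch [L] proved the convexity estimate for (b) when $\beta\le\beta_0(n,k)$ is small, so that $f$ is close to $H$.
* Exterior noncollapsing was proved for convex hypersurfaces and inverse-concave speeds by Andrews–Langford [AL]. Sheng–Zhu [SZ] gave a criterion in the nonconvex case. They verified it for a perturbation of $H$ whose size depends on the initial hypersurface.

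Thus the convexity estimate was open for every speed in (a) with $2\le k\le n-2$, and for the $k$-harmonic mean with $3\le k\le n-1$.

### New results

For $\lambda,\mu\in\Gamma$, with entries in any order and $\mu_i>-s$, put
$$\mathcal G_s(\lambda,\mu)=f(\mu)-\sum_i\dot f^i(\lambda)\mu_i+\sum_i\dot f^i(\lambda)\frac{(\mu_i-\lambda_i)^2}{\mu_i+s}.$$
This expression comes from [AL]; see also [SZ]. On the positive cone, $\mathcal G_0\ge0$ is inverse-concavity. The following condition asks for an arbitrarily small shift.

**(S)** For every compact $K\subset\{f=1\}$ and every $C$ there is $s>0$ such that $\mathcal G_s(\lambda,\mu)\ge0$ whenever $\lambda\in K$, $\mu\in(0,C]\cdot K$ and $\min\mu_i>-s$.

Since $\mathcal G_s$ decreases in $s$, the same then holds for all smaller $s>0$.

**Theorem A.** *Let $f$ be one of the speeds (a) or (b), or any admissible speed satisfying (S). For every flow and every $\varepsilon>0$ there is $C_\varepsilon$ such that*
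$$\lambda_1(y,t)\ \ge\ \inf_{x\in M_t\setminus\{y\}}\frac{2\langle y-x,\nu(y,t)\rangle}{|x-y|^2}\ \ge\ -\varepsilon F(y,t)-C_\varepsilon .$$
*If $F(y_j,t_j)\to\infty$, then the flows rescaled by $F(y_j,t_j)$ about $(y_j,t_j)$ subconverge smoothly on $\mathbb R^{n+1}\times(-\infty,0]$ to a convex ancient solution.*

**Theorem B.** *Let $f$ be any admissible speed. Every flow satisfies $|\nabla^mA|\le C_mF^{m+1}$ for all $m$, and has an exterior tangent ball of radius $c/F$ at every point. Let $(x_0,T)$ be a limit of points at which $F\to\infty$. Then every sequence of parabolic blow-ups about $(x_0,T)$ subconverges for $t<0$, smoothly and with multiplicity one, to a round shrinking $S^m\times\mathbb R^{n-m}$ with $2\le m\le n$.*

Our constants depend on the flow and come from compactness arguments. We use embeddedness, whereas [HS] and [L] allow immersions.

### The idea

Caputo, Daskalopoulos and Sesum [CDS] controlled the degenerate $Q_k$ flow of convex hypersurfaces with the Jacobi field $\langle X-P,\nu\rangle+2tF$, which goes back to Smoczyk [Sm]. The term $\langle X-P,\nu\rangle$, with a freely chosen pole $P$, also appears in our argument.

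A region is convex exactly when $\langle X-P,\nu\rangle\ge0$ for all poles $P$ in it. We apply the maximum principle jointly in the point and the pole, using the two-point technique of [A2, AL]. This propagates almost-convexity from large scales to small ones (§6–7). At large scales a bounded subsolution, which replaces Huisken's monotonicity formula, forces the flow to be cylindrical (§4).

## 2. Preliminaries

The letters $c,C$ denote positive constants depending only on the flow. Put $v=1/F$ and $a=\dot F(A)$. Then $cI\le a\le CI$, $\operatorname{tr}(aA)=F$, and $H$ and $|A|$ are comparable to $F$. With $L=a^{ij}\nabla_i\nabla_j$, define
$$\mathcal J=\partial_t-L-\operatorname{tr}(aA^2),\qquad \mathcal D\varphi=v\,\mathcal J(F\varphi)=(\partial_t-L)\varphi-2a(\nabla\log F,\nabla\varphi).$$
The chain rule reads $\mathcal D\chi(\varphi)=\chi'\mathcal D\varphi-\chi''a(\nabla\varphi,\nabla\varphi)$. The standard evolution equations [A1], in an evolving orthonormal frame, are
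$$(\partial_t-L)X=0,\quad \partial_t\nu=\nabla F,\quad \mathcal J\nu=0,\quad \mathcal JF=0,\quad \mathcal JA_{ij}=\ddot F(\nabla_iA,\nabla_jA).$$
They give $\mathcal J\langle X-P,\nu\rangle=-2F$, and
$$\mathcal Dv=-\operatorname{tr}(aA^2)\,v\le-c/v,\qquad \mathcal D(v\nu)=0,\qquad \mathcal D(v\langle X-P,\nu\rangle)=-2.\tag{2.1}$$
In particular $v$ is bounded and $T<\infty$. The regions $\Omega_t$ are strictly nested.

We use three published results.

* **Interior noncollapsing** [ALM1]. There is $\alpha>0$ such that every point of $M_t$ has an inscribed tangent ball of radius $\alpha v$.
* **Interior regularity** (Krylov [K] and Schauder theory). A bound for $|A|$ on a backward parabolic neighbourhood bounds all derivatives of $A$ at its centre.
* **The cylindrical estimate for $Q_k$** [LL, Theorem 1.1 with $m=n-k$]. For every $\eta>0$ we have $\lambda_n\le(k+\eta)F+C_\eta$.

We write $Y=(y,s)$ for points of the flow, and $d(Y,Y')=(|y-y'|^2+|s-s'|)^{1/2}$. A *blow-up sequence* is a sequence of parabolic rescalings of the flow, with factors tending to $\infty$, about space-time points whose times tend to $T$. On a rescaled flow we only use times $t\le0$, and we put $\varrho=(|X|^2-t)^{1/2}$.

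## 3. Derivative estimates

**Proposition 3.1.** *We have $|\nabla^mA|\le C_mF^{m+1}$.*

*Proof.* Suppose not. Rescaling at an intermediate scale, we obtain a blow-up sequence, indexed by $j$, with
$$0\in M_0,\qquad \nu(0,0)=e_{n+1},\qquad v(0,0)\to\infty,\qquad |\nabla^mA|(0,0)\to\infty.$$
By noncollapsing, every compact subset of $\{x_{n+1}<0\}$ eventually lies in $\Omega_0$. Write $x=(x',x_{n+1})$.

*Step 1: every point $(p,0)$ is a limit of points outside $\Omega_{-2}$.* (Compare the half-space convergence in [HK].)

Otherwise $B_{2r}(p,0)\subset\Omega_{-2}$ along a subsequence, for some $r>0$. For $-2\le t\le0$ put
$$\varphi=r^2-|x'+tp/2|^2,\qquad u=\delta(e^{-Nt}\varphi^2-r^4/2).$$
For large $N$ and every matrix $cI\le\tilde a\le CI$, on $\{\varphi\ge0\}$ we have
$$u_t-\tilde a^{ij}u_{ij}\le\delta e^{-Nt}\big(-N\varphi^2+C_{p,r}\varphi-c(r^2-\varphi)\big)<0 .$$
Choose $\delta>0$ so that $|u|<r$ and $|Du|\le1$ there.

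For large $j$, the compact set $\{\varphi\ge0,\ -r\le x_{n+1}\le u\}$ lies in $\Omega_t$ at $t=-2$. Its side and bottom lie in $\Omega_t$ for all $t\le0$. At a first contact, $M_t$ would be locally a graph $g\ge u$ with $g_t=\tilde a^{ij}g_{ij}$, because $F=\operatorname{tr}(aA)$. This contradicts the strict inequality for $u$. So there is no contact, and $u(0,0)>0$ gives $0\in\Omega_0$, which is false.

We can therefore choose $\eta=\eta_j\to0$ such that:

* each point of $\{|x'|\le4,\ x_{n+1}=0\}$ is within $\eta/10$ of the complement of $\Omega_{-2}$;
* $\{|x'|\le4,\ -4\le x_{n+1}\le-\eta/2\}\subset\Omega_0$.

*Step 2: separating the lower sheet.* Let $S=\{|x'|\le2,\ |x_{n+1}|\le\eta\}$. Call an open ball *large* if it has radius $\alpha/(2\eta)$, lies in $\Omega_{-2}$ and meets $S$.

Large balls cover $S\cap\overline\Omega_{-1}$. Indeed, for $y$ in this set, $\operatorname{dist}(y,M_t)\in(0,2\eta]$ for $-2\le t<-1$. Its time derivative is almost everywhere $-F$, evaluated at a nearest point. So some nearest point has $F\le2\eta$, and its inscribed ball of radius $\alpha/(2\eta)$ contains $y$.

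By Step 1, any sequence of large balls subconverges to one of the half-spaces $\{\pm x_{n+1}<0\}$. So for large $j$ every large ball is either *lower* or *upper*, and near $S$ its boundary is a graph of slope $o(1)$ over $\{|x'|\le4\}$. By the choice of $\eta$, lower balls meet $S$ only in $\{x_{n+1}\le\eta/2\}$, and upper balls only in $\{x_{n+1}\ge-\eta/2\}$.

Suppose $p\in S$ lies in both a lower and an upper ball. In $\overline B_1(p)$, the complement of $\Omega_{-2}$ then omits $p$ and lies in
$$\{|x_{n+1}-p_{n+1}|\le o(1)|x'-p'|\}.$$
It also contains a point within $2\eta$ of $p$. Hence $\varphi=|x'-p'|^2-n(x_{n+1}-p_{n+1})^2$ attains its minimum over this complement at a point of $M_{-2}\cap B_1(p)$, where $\nu=D\varphi/|D\varphi|$ is almost horizontal. At that point
$$0\le\Delta_{M}\varphi=2(n-1)-2n+o(1)-H|D\varphi|<0,$$
which is absurd.

Thus the part $S^-$ of $S\cap\overline\Omega_{-1}$ covered by lower balls is relatively open and closed. The sets $M_t^-=M_t\cap S^-$, $-1\le t\le0$, lie in $\{|x_{n+1}|\le\eta/2\}$, so they form a properly embedded flow in $\{|x'|<2\}$. Also $0\in M_0^-$, because the segment from $0$ to $-\eta e_{n+1}$ lies in $S\cap\overline\Omega_0$.

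Consider points of $M^-$ at which $v$ stays bounded below. Their inscribed balls and Step 1 force $\nu\to\pm e_{n+1}$. The minus sign is impossible, since the upward vertical segment would then stay in $S^-$ up to height $\eta$. Therefore
$$v(1-\nu_{n+1})\to0\quad\text{uniformly on }M^-\cap\{v\le1\}.$$

*Step 3: a curvature bound.* We imitate the directional monotonicity argument from the obstacle problem. On the compact set $\mathcal P=M^-\cap\{\varrho\le1,\ v\le\frac14\}$, put
$$W=(\nu_{n+1}-\tfrac12)v-v^2.$$
Then $W\ge v/4-o(1)$ and $|W|\le2v$. By (2.1), $\mathcal DW\ge c/v+c|\nabla v|^2$.

Fix a small $\kappa>0$ and let $\phi_b=\kappa(b-\varrho^2)^3$ for $-1\le b\le\frac12$. For large $j$ we have $W>\phi_{-1}$ on $\mathcal P$. We also have $W>\phi_b$, for all $b$, where $\varrho=1$ or $v=\frac14$.

Suppose there is a first $b$ for which $W=\phi_b$ somewhere. At that point $|\nabla\phi_b|^2\le C\kappa|\phi_b|\le C\kappa v$, and
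$$\frac cv+c|\nabla v|^2\le\mathcal DW\le\mathcal D\phi_b\le C\kappa+\frac{C|\nabla\phi_b||\nabla v|}{v}\le\frac{C\kappa}v+c|\nabla v|^2 .$$
This is false for small $\kappa$. Hence $W>\phi_{1/2}$, and $v\ge c$ on $M^-\cap\{\varrho\le\frac12\}$. Interior regularity now bounds $|\nabla^mA|(0,0)$, a contradiction. ∎

**Corollary 3.2.** *Let $Y=(y,s)$ with $s\ge T/2$. The part of the flow within distance $cv(Y)$ of $Y$ lies in a single graph over $T_yM_s$, with scale-invariant bounds on all derivatives, on which $\frac12v(Y)\le v\le2v(Y)$. Consequently there are exterior tangent balls of radius $cv$, and for times at least $T/2$,*
$$v(Y)\le2v(Y')+C\,d(Y,Y').\tag{3.1}$$

*Proof.* Proposition 3.1 gives $|\nabla v|+|\partial_tv^2|\le C$, and hence a sheet through $Y$ with these properties. At each time, nearby points on its inner side are covered by inscribed balls. Nearby points on its outer side were swept out by the sheet at earlier times. So there is no second sheet. ∎

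**Lemma 3.3.** *There is $\delta>0$ with the following property. Let $Y=(y,s)$, $v(Y)\le\delta r$ and $r^2<s$. Let $\mathcal P$ be the set of points of the flow with $t\le s$, $d(\cdot,Y)\le r$ and $v\le\delta r$. If $W\ge0$ and $\mathcal DW\ge0$ on $\mathcal P$, then some $Y'\in\mathcal P$ satisfies $v(Y')=\delta r$ and $W(Y')\le2W(Y)$.*

*Proof.* Put $\phi=\frac12+\frac v{2\delta r}-\frac{|X-y|^2+s-t}{r^2}$. For small $\delta$,
$$\mathcal D\phi\le-\frac c{\delta rv}+\frac C{r^2}+\frac C{rv}<0\quad\text{on }\mathcal P.$$
For $m>2W(Y)$, the function $m\phi-W$ has a positive maximum on $\mathcal P$. This is not attained at an interior point, nor where $d(\cdot,Y)=r$, since there $\phi\le0$. So it is attained where $v=\delta r$, and there $W<m\phi\le m$. Let $m\downarrow2W(Y)$. ∎

## 4. A subsolution that detects cylinders

Let $G=H+|A|$, a function also used in [LL]. For a small fixed $\kappa>0$ define the bounded, scale-invariant functions
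$$D=\frac{|\nabla A|}{F^2}+\frac{|\nabla^2A|}{F^3},\qquad U=\frac GF+\kappa\frac{|\nabla A|^2}{F^4}.$$

**Lemma 4.1.** *At any point, after scaling so that $F=1$ there,*
$$\mathcal DU\le-cD^2,\qquad |\nabla U|+|\partial_tU|+|\nabla F|\le CD,\qquad\partial_tF\ge c-CD,\tag{4.1}$$
$$|\lambda_i|(\lambda_n-\lambda_i)\le CD,\qquad\lambda_1\ge-CD.\tag{4.2}$$
*Moreover, there are $N$ and $\gamma\in(0,1)$ such that $h=(Fe^{-NU})^\gamma$ satisfies $\mathcal Dh\ge cF^2h$.*

*Proof.* We have
$$\mathcal JG=\dot G^{ij}\ddot F(\nabla_iA,\nabla_jA)-a^{ij}\ddot G(\nabla_iA,\nabla_jA).$$
The first term is nonpositive because $\dot G\ge0$. The second is nonpositive and vanishes only if $\nabla A=\omega\otimes A$ for some covector $\omega$. Since $A$ has rank at least two, the Codazzi equations then force $\omega=0$. By compactness of $K$, it follows that $\mathcal JG\le-c|\nabla A|^2$.

Differentiate the evolution equation of $A$. Every term of $(\partial_t-L)\nabla A$ contains a factor $\nabla A$, so this tensor is $O(|\nabla A|)$ by Proposition 3.1. Hence
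$$\mathcal D(|\nabla A|^2/F^4)\le-c|\nabla^2A|^2+C|\nabla A|^2 .$$
This gives the first inequality for small $\kappa$. The rest of (4.1) follows from $\partial_tA=\operatorname{tr}(aA^2)A+O(D)$ and Proposition 3.1.

Simons' identity gives $|\lambda_i\lambda_n(\lambda_n-\lambda_i)|\le C|\nabla^2A|$. Since $\lambda_n\ge c$, this proves (4.2).

Finally, $\mathcal D\log F=\operatorname{tr}(aA^2)-a(\nabla F,\nabla F)$. So $\mathcal D(\log F-NU)\ge c$ for large $N$. The gradient of $\log F-NU$ is bounded, so the chain rule gives the last claim for small $\gamma$. ∎

Below, a *cylinder* is a round $S^m\times\mathbb R^{n-m}$ with $2\le m\le n$.

**Lemma 4.2.** *Suppose a blow-up sequence and a number $\Theta$ satisfy:*

1. *$U\le\Theta+o(1)$ on $\{\varrho\le r\}$, for each $r$;*
2. *there are points $Y_j\to(0,0)$ with $v(Y_j)\to0$ and $U(Y_j)\to\Theta$.*

*Then a subsequence converges for $t<0$, smoothly and with multiplicity one, to a cylinder which shrinks onto a linear subspace at $t=0$.*

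*Proof.* Fix $r>0$ and apply Lemma 3.3 at $Y_j$ to $W=\Theta+o(1)-U\ge0$. We obtain points with $\varrho\le r+o(1)$, $v=\delta r$ and $U\to\Theta$. Near them, Corollary 3.2 gives a smooth subsequential limit on which $U$ attains its maximum $\Theta$, at some time $t_r\in[-r^2,0]$.

By the strong maximum principle and (4.1), $U\equiv\Theta$ and $\nabla A\equiv0$ on a backward neighbourhood. That neighbourhood is therefore a piece of a shrinking cylinder. Repeat the argument from its points. On the cylinder $v$ is constant in space and increases backward in time, so the successive neighbourhoods have size bounded below. We obtain as a limit the complete cylinder, for all $t\le t_r$.

Each point of space lies on at most one $M_t$. So on the region swept out by this cylinder, the arrival times converge smoothly to a quadratic polynomial $T_r-c_r\operatorname{dist}(\cdot,V_r)^2$, where $V_r$ is the axis.

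Take a diagonal subsequence for $r=1,\frac12,\frac13,\dots$. Any two of these regions overlap, so the polynomial and its axis $V$ do not depend on $r$. At time $t_r$ the cylinder has radius $O(r)$ and meets $\overline B_r(0)$. Hence $T_r=0$ and $0\in V$, and the convergence holds on $\mathbb R^{n+1}\setminus V$.

It remains to exclude points of the flows converging to $V\times\{t<0\}$. If $v$ stays bounded below at such points, the sheets through them have an $n$-dimensional limit locally contained in $V$, which is impossible. If $v\to0$, apply Lemma 3.3 with $W=0$ and small $r$. This gives nearby points with $v=\delta r$. They stay away from the cylinder, so they also converge to $V$, and we are in the first case. ∎

**Proof of Theorem B.** Only the last statement remains. By (3.1), $v\le C\,d(\cdot,(x_0,T))$ near $(x_0,T)$. So Lemma 4.2 applies to every blow-up sequence about $(x_0,T)$, with $\Theta=\limsup_{Y\to(x_0,T)}U(Y)$. ∎

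**Lemma 4.3.** *Every blow-up sequence with $0\in M_0$ and $v(0,0)=1$ has a subsequence with the following property. For all $\Lambda,\delta_1>0$ there is $R_0$ such that, for every $R_1$ and all large $j$, each point with $R_0\le\varrho\le R_1$ and $v\ge\delta_1\varrho$ has an exterior tangent ball of radius $\Lambda v$.*

*Proof.* Pass to a subsequence such that $\Theta(i)=\lim_j\sup_{\varrho\le i}U$ exists for each integer $i$. Put $\Theta=\lim_i\Theta(i)$.

Suppose the property fails. Then for each $i$ there are $R_1(i)$ and arbitrarily large $j$ with a bad point $Y_i$ satisfying $i^2\le\varrho(Y_i)\le R_1(i)$. Choose $j=j(i)$ so large that
$$\sup_{\varrho\le iR_1(i)}U\le\Theta+1/i,\qquad\sup_{\varrho\le i}U\ge\Theta(i)-1/i,$$
and so that a further rescaling by $1/\varrho(Y_i)$ still gives a blow-up sequence. By (3.1), this new sequence satisfies the hypotheses of Lemma 4.2. It therefore subconverges to a shrinking cylinder.

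The bad points now have $\varrho=1$ and $\delta_1\le v\le C$. By Corollary 3.2 their times stay away from $0$, since $v\to0$ on the cylinder as $t\to0$. Smooth convergence to a convex hypersurface then gives them exterior balls of radius $\Lambda v$. This is a contradiction. ∎

## 5. The algebra of the speeds

**Lemma 5.1.** *For $f$ in (a) or (b) there are smooth vector-valued functions $\xi_1,\dots,\xi_n$ on $\Gamma$, homogeneous of degree zero, such that*
$$|\xi_i|^2=\dot f^i,\qquad\sum_i\lambda_i\langle\xi_i(\lambda),\xi_i(\mu)\rangle\ge f(\lambda)\quad\text{for all }\lambda,\mu\in\Gamma.\tag{5.1}$$

*Proof.* Components are indexed by sets $I\subset\{1,\dots,n\}$, and $\xi_{i,I}=0$ unless $i\in I$.

In case (b), write $1/f=\sum_I\beta_I/\ell_I$ with $\ell_I=\sum_{i\in I}\lambda_i$. Then $\xi_{i,I}=\sqrt{\beta_I}\,f/\ell_I$ satisfies (5.1), with equality.

For $Q_k$, $k\ge1$, we unroll the Marcus–Lopes recursion [ML]; compare [Brä]. Let $\lambda_I=\prod_{i\in I}\lambda_i$, and let $(\lambda|I)$ be $\lambda$ with the entries in $I$ deleted. For $i\in I$ and $m=|I|\le k$, put
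$$\xi_{i,I}(\lambda)=\Big(m\binom km\Big)^{-1/2}\,\frac{\lambda_{I\setminus\{i\}}\,\sigma_{k-m}(\lambda|I)}{\sigma_{k-1}(\lambda)} .$$
The polynomial $\sigma_{k-1}(\lambda)\sigma_{k-1}(\mu)\sum_i\lambda_i\langle\xi_i(\lambda),\xi_i(\mu)\rangle$ is a combination of monomials $\lambda_S\mu_{S'}$ with $|S|=k$ and $|S'|=k-1$. If $p=|S\cap S'|$, the coefficient of such a monomial is
$$\sum_m\frac{(k-p)\binom p{m-1}}{m\binom km}=1 .$$
Indeed, the $m$-th term is the probability that, in a random ordering of $S$, the first element outside $S'$ is in position $m$.

So $\sum_i\lambda_i\langle\xi_i(\lambda),\xi_i(\mu)\rangle=Q_k(\lambda)$. Subtract the same identity with $\lambda$ and $\mu$ interchanged, and let $\mu\to\lambda$. This gives $|\xi_i|^2=\dot Q_k^i$.

Finally, a speed in (a) is the geometric mean of $Q_{l+1},\dots,Q_k$. Take the direct sum of the vectors for these $Q_m$, each multiplied by $(f/((k-l)Q_m))^{1/2}$. Then $|\xi_i|^2=\dot f^i$. The sum in (5.1) equals
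$$\frac1{k-l}\sum_m\Big(\frac{f(\lambda)f(\mu)Q_m(\lambda)}{Q_m(\mu)}\Big)^{1/2},$$
which is at least $f(\lambda)$ by the arithmetic–geometric mean inequality. ∎

Put $\Phi(\lambda)=(\lambda_i\xi_i(\lambda))_i$. This map is smooth, nowhere zero and homogeneous of degree one.

**Lemma 5.2.** *Let $f$ be in (a) or (b), $\lambda\in K$ and $\mu\in(0,C]\cdot K$. If $0<s\le1$ and $\min\mu_i>-s$, then*
$$\mathcal G_s(\lambda,\mu)\ge c|\Phi(\lambda)-\Phi(\mu)|^2-Cs|\lambda-\mu|^2.\tag{5.2}$$
*Unless $f=Q_k$, we also have*
$$|\lambda-\mu|\le C|\Phi(\lambda)-\Phi(\mu)|,\tag{5.3}$$
*and hence (S) holds. For $f=Q_k$, (5.3) holds uniformly for $\lambda$ in any compact subset of $K$ consisting of vectors with at least $k+1$ nonzero entries.*

*Proof.* Expanding the squares and using Euler's identity gives
$$\begin{aligned}\mathcal G_s={}&\sum_i\frac{|(\lambda_i+s)\xi_i(\lambda)-(\mu_i+s)\xi_i(\mu)|^2}{\mu_i+s}-s\sum_i|\xi_i(\lambda)-\xi_i(\mu)|^2\\&+2\Big(\sum_i\lambda_i\langle\xi_i(\lambda),\xi_i(\mu)\rangle-f(\lambda)\Big).\end{aligned}$$
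Since $|\xi_i(\lambda)-\xi_i(\mu)|\le C|\lambda-\mu/f(\mu)|\le C|\lambda-\mu|$, this proves (5.2).

For (5.3), let $\lambda_n$ be the largest entry of $\lambda$. We claim that each function $\mu_i/\mu_n$, $i<n$, is a quotient of two components of $\Phi(\mu)$, with a denominator that does not vanish at $\lambda$.

* In case (b), use the components $(i,I)$ and $(n,I)$, for a $k$-set $I$ containing $i$ and $n$.
* In case (a), suppose $Q_m$ is a factor of $f$ and $\lambda$ has at least $m+1$ nonzero entries. Choose an $(m-1)$-set $I$ avoiding $i$ and $n$, with $\lambda_I\ne0$. Use the components proportional to $\mu_{I\cup\{i\}}$ and $\mu_{I\cup\{n\}}$.

Every vector in $\Gamma_k$ has at least $k$ nonzero entries. So we can take $m=k-1$ if $l\le k-2$, and $m=k$ under the stated hypothesis for $Q_k$. This proves the claim.

We may assume that $\tau=|\Phi(\lambda)-\Phi(\mu)|$ is small. The claim gives $\mu/\mu_n=\lambda/\lambda_n+O(\tau)$, and $\mu_n>0$ because $\sum\mu_i>0$. Homogeneity gives $\Phi(\mu)=(\mu_n/\lambda_n)(\Phi(\lambda)+O(\tau))$. Hence $\mu_n/\lambda_n=1+O(\tau)$, which proves (5.3). The constants are uniform by compactness. ∎

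## 6. The maximum principle with a moving pole

From now on $f$ is as in Theorem A. We may assume that $F$ is unbounded, since otherwise Theorem A follows from Corollary 3.2. Let $U_*=\limsup_{F\to\infty}U$. For small $\varepsilon>0$ put
$$\psi=U_*+\varepsilon^9-U,\qquad q=\varepsilon F\int_0^\psi e^{-r^{1/4}}dr .$$
Where $F$ is large, depending on $\varepsilon$, we have $\varepsilon^9/2\le\psi\le C$. At such a point scale so that $F=1$, and put $s_0=\varepsilon\psi^{3/4}$. Then (4.1) and the chain rule give
$$c\varepsilon\psi\le q\le\varepsilon\psi\le Cs_0,\qquad|\nabla q|\le C\varepsilon D,\qquad\partial_tq\ge cq-C\varepsilon D,\tag{6.1}$$
$$\mathcal Jq\ge c\varepsilon\big(D^2+\psi^{-3/4}|\nabla\psi|^2\big)\ge c\varepsilon D^2+c|\nabla q|^2/s_0 .\tag{6.2}$$
The constants $c,C$ do not depend on $\varepsilon$.

**Proposition 6.1.** *Given $c_0>0$, let $\varepsilon$ be sufficiently small, and let $F(Y)$ be sufficiently large depending on $\varepsilon$. Let $z>0$ be smooth near $Y$, with*
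$$\mathcal Jz\ge c_0F^2z,\qquad F|\nabla z|+|\partial_tz|\le F^2z/c_0\qquad\text{at }Y.$$
*For $x\in\overline\Omega_t$ define*
$$\Psi(x,y,t)=\langle x-y,\nu(y,t)\rangle-\tfrac12q(y,t)|x-y|^2-z(y,t).$$
*If $\Psi\le0$ for all such $x$ and all $(y,t)$ in a backward neighbourhood of $Y$, then $\Psi(\cdot,Y)<0$.*

*Proof.* Suppose $\Psi(x,Y)=0$, where $Y=(y,t)$. Scale so that $F(Y)=1$, and allow constants to depend on $c_0$. Write
$$w=x-y=w_1e_1+w_\nu\nu,$$
with $e_1$ a unit tangent vector and $w_1\ge0$. Then $w_\nu=\frac12q|w|^2+z>0$. Put
$$\mathcal N=\tfrac12|w|^2\mathcal Jq+\mathcal Jz>0.$$
By (6.2),
$$\varepsilon D^2|w|^2+z\le C\mathcal N,\qquad|w|^2|\nabla q|^2\le Cs_0\mathcal N.\tag{6.3}$$

*Step 1: a fixed pole.* The point $x$ lies in the region at all earlier times. Holding it fixed, we get
$$0\le\mathcal J_y\Psi=2+q\operatorname{tr}a-2w_1a(\nabla q,e_1)-\mathcal N.\tag{6.4}$$
With (6.3), this gives $\mathcal N\le C$. Hence $z\le C$ and $D|w|\le C\varepsilon^{-1/2}$. We also have
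$$0\le\partial_t\Psi=1+\langle w,\nabla F\rangle-\tfrac12|w|^2\partial_tq-qw_\nu-\partial_tz,$$
so $(cq-C\varepsilon D)|w|^2\le C\varepsilon^{-1/2}$. Therefore
$$\text{either}\quad q\le C\varepsilon D\quad\text{or}\quad q|w|^2\le C\varepsilon^{-1/2}.\tag{6.5}$$
In both cases $q|w|\le C\varepsilon^{1/4}$.

The condition $\nabla_y\Psi=0$ reads $w_1(A+q)e_1=\frac12|w|^2\nabla q+\nabla z$. Let $E=w_1|(A+q)e_1|$. Using $A\ge-CD$ for the last inequality, we find
$$E\le\tfrac12|w|^2|\nabla q|+Cz\le C(\varepsilon D|w|^2+z),\qquad qw_1\le E+CD|w|.\tag{6.6}$$

*Step 2: the tangent plane at the pole.* The gradient of $\Psi$ in $x$ is $\nu-qw$. Its length is $\theta=\sqrt{1-2qz}\in[\frac12,1]$. Since $x$ is a maximum point over $\overline\Omega_t$, we have $x\in M_t$ and $\nu-qw=\theta\nu_x$.

Let $O$ be the rotation in the $(e_1,\nu)$-plane taking $\nu$ to $\nu_x$. Its angle $\phi$ is small, with $\sin\phi=qw_1/\theta$. One computes $\langle w,Oe_1\rangle=w_1/\theta$.

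Identify $T_yM_t$ with $T_xM_t$ by $O$, and put $B=\theta\,O^\top A(x)O$. On $M_t\times M_t$,
$$\nabla^x\nabla^x\Psi=-(B+q),$$
$$\nabla^y_i\nabla^x_l\Psi=\langle(A+q)e_i-(\nabla_iq)w,Oe_l\rangle=(A+q)_{il}-p_i\delta_{l1},$$
where
$$p=(1-\cos\phi)(A+q)e_1+\theta^{-1}w_1\nabla q .$$
In particular $B+q\ge0$. Put $p'=p-w_1\nabla q$. We claim that
$$|p|^2\le Cs_0\mathcal N,\qquad|p'|\le C\varepsilon^{1/4}\mathcal N.\tag{6.7}$$

We have $|p'|\le Cq^2w_1E+Cqz$. The first bound in (6.6) and $q|w|\le1$ give $|p|\le C(|w||\nabla q|+qz)$. With (6.3), this proves the first inequality.

For the second, it remains to estimate $q^2w_1E$. In the first case of (6.5), it is at most $Cq^2|w|^2\le C\varepsilon\mathcal N$. In the second case, (6.3) and (6.6) give
$$qE^2\le C\varepsilon^{1/2}\mathcal N,\qquad q(qw_1)^2\le C\mathcal N.$$
The geometric mean of these two bounds proves (6.7).

*Step 3: a moving pole.* Now let $x$ move with the flow. This adds $-F(B)$ to $\partial_t\Psi$. For any matrix $\Lambda$, contract the nonpositive Hessian of $\Psi$ with $a^{ij}$ along the vectors $(O\Lambda e_i,e_i)$. We obtain
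$$0\le\mathcal J_y\Psi-F(B)-2\operatorname{tr}\big(a(A+q)\Lambda\big)+2a(p,\Lambda^\top e_1)+\operatorname{tr}\big(a\Lambda^\top(B+q)\Lambda\big).$$
Taking $\Lambda=0$ shows that $F(B)\le C$.

Next write $\Lambda=I+\Xi$ and $\Delta=B-A$. By (6.4),
$$\begin{aligned}\mathcal N\le{}&\operatorname{tr}(aB)-F(B)+2\operatorname{tr}(a\Delta\Xi)+\operatorname{tr}\big(a\Xi^\top(B+q)\Xi\big)\\&+2a(p',e_1)+2a(p,\Xi^\top e_1).\end{aligned}$$
By (6.7), the second line is at most $\frac12\mathcal N+C_1s_0\operatorname{tr}(a\Xi^\top\Xi)$ for small $\varepsilon$. Put $s=q+C_1s_0\le Cs_0$, so that $B+s>0$. Choosing $\Xi=-(B+s)^{-1}\Delta$ gives
$$\tfrac12\mathcal N\le\operatorname{tr}(aB)-F(B)-\operatorname{tr}\big(a\Delta(B+s)^{-1}\Delta\big).$$

Let $u_i$ and $u_l'$ be orthonormal eigenvectors of $A$ and $B$, with eigenvalues $\lambda_i$ and $\mu_l$. Then $\langle\Delta u_i,u'_l\rangle=(\mu_l-\lambda_i)\langle u_i,u_l'\rangle$. So the right side above and $|\Delta|^2$ are affine functions of the doubly stochastic matrix $\langle u_i,u_l'\rangle^2$.

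By Birkhoff's theorem, this matrix is an average of permutation matrices. Write $\mathbb E$ for the corresponding average over the orderings $\mu$ of the eigenvalues of $B$. Then
$$0<\tfrac12\mathcal N\le-\mathbb E\,\mathcal G_s(\lambda,\mu),\qquad|\Delta|^2=\mathbb E|\lambda-\mu|^2.\tag{6.8}$$
Since $s\le C\varepsilon$, this is impossible under (S). By Lemma 5.2, only the case $f=Q_k$ remains.

*Step 4: the speed $Q_k$.* Let $\lambda^0=(0,\dots,0,k,\dots,k)$, with $k$ nonzero entries, so that $f(\lambda^0)=1$. We have $q\ge c\varepsilon^{10}$, and the unscaled value of $F(Y)$ is as large as we wish. So the cylindrical estimate gives
$$\max\lambda_i\le k+q,\qquad\max\mu_i\le kf(\mu)+q.\tag{6.9}$$

If a vector of $\Gamma_k$ has exactly $k$ nonzero entries, they are positive and $1/f$ is the sum of their reciprocals. So $\lambda^0$ is the only increasingly ordered such vector with $f=1$ and all entries at most $k$.

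Fix a small $d_0>0$. If $|\lambda-\lambda^0|\ge d_0$ and $\varepsilon$ is small, then (6.9) confines $\lambda$ to a compact set on which (5.3) holds, with a constant depending on $d_0$. Then (5.2) contradicts (6.8) for small $\varepsilon$.

So suppose $|\lambda-\lambda^0|<d_0$. The constants below do not depend on $d_0$. By (4.2) and $f(\lambda)=1$, we have $|\lambda-\lambda^0|\le CD$.

We first bound $\psi$. Take a local limit at points where $F\to\infty$ and $U\to U_*$. At its base point $0\le\mathcal DU\le-cD^2$. By (4.2), $U_*$ is therefore the value of $G/F$ on some $S^m\times\mathbb R^{n-m}$ with $m\ge k$. This value is $k(m+\sqrt m)/(m-k+1)$, which is largest for $m=k$. Hence $U_*\le G(\lambda^0)$, and
$$\psi\le\varepsilon^9+C\min(D,d_0).\tag{6.10}$$

Next we show that, for each ordering $\mu$,
$$|\mu-\lambda^0|\le C(\tau+q),\qquad\text{where }\tau=|\Phi(\mu)-\Phi(\lambda^0)|.$$
We may assume that $\tau$ is small. The components of $\Phi(\mu)$ with $|I|=k$ are $k^{-1/2}\mu_I/\sigma_{k-1}(\mu)$. Summing them over $I$ gives $f(\mu)=1+O(\tau)$. Taking quotients gives $\mu_i=O(\tau)$ for $i\le n-k$. With (6.9), we get $\mu_i-\lambda_i^0\le C\tau+q$ for all $i$. On the other hand, concavity gives
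$$\sum_i\dot f^i(\lambda^0)(\mu_i-\lambda_i^0)\ge f(\mu)-1\ge-C\tau.$$
Since all $\dot f^i(\lambda^0)>0$, the bound follows.

Put $D'=D+q$. We have shown that $|\lambda-\mu|\le C(|\Phi(\lambda)-\Phi(\mu)|+D')$. By (5.2) and (6.8),
$$\mathcal N+\mathbb E|\Phi(\lambda)-\Phi(\mu)|^2\le Cs_0|\Delta|^2.\tag{6.11}$$
For small $\varepsilon$, these two inequalities imply $|\Delta|\le CD'$.

If $|w|\le c$, Corollary 3.2 joins $y$ to $x$ by a geodesic of length $\ell\le2|w|$. Parallel transport along it differs from $O$ by at most $C\ell^3$. Indeed, let $\dot\nu$ be the initial derivative of $\nu$ along the geodesic. Both maps, followed by projection to $T_yM_t$, equal $I-\frac12\ell^2\dot\nu\otimes\dot\nu$ up to terms of order $\ell^3$.

Also $1-\theta\le2qz\le2q|w|$. Taylor's theorem therefore gives $|\Delta|\le C(D'|w|+|w|^3)$ when $|w|\le c$. Put $\omega=\min(|w|,1)$. Since $\min(D',|w|^3)\le|w|D'^{2/3}$, the two bounds on $\Delta$ give $|\Delta|\le C\omega D'^{2/3}$ for all $w$. By (6.11),
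$$\mathcal N\le C\varepsilon\psi^{3/4}\omega^2D'^{4/3}.\tag{6.12}$$

For a lower bound, note that $qw_\nu\le\frac12q|w|+z$. With (6.6), this gives
$$q|w|\le2qw_1+2z\le C\big(D|w|(1+|w|)+z\big).$$
Thus $q\omega\le C(D|w|+z)$, and (6.3) yields $\varepsilon\omega^2D'^2\le C\mathcal N$. Comparing with (6.12), we obtain
$$D'\le C\psi^{9/8}.$$
If $d_0$ and $\varepsilon$ are small, (6.10) now forces $\psi\le2\varepsilon^9$. But then $c\varepsilon\psi\le q\le D'\le C\psi^{9/8}$ gives $\varepsilon\le C\varepsilon^{9/8}$. This is false for small $\varepsilon$. ∎

## 7. Proof of Theorem A

**The nonconvexity defect tends to zero.** Fix a small $\varepsilon$. Where $F$ is large, define
$$Z(y,t)=v\max_{x\in\overline\Omega_t}\Big(\langle x-y,\nu\rangle-\tfrac12q|x-y|^2\Big).$$
Then $0\le Z\le v/(2q)\le C\varepsilon^{-10}v^2$. Moreover, $Z=0$ at points with an exterior tangent ball of radius $C\varepsilon^{-10}v$. We claim that
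$$Z/v^2\to0\quad\text{as }F\to\infty.\tag{7.1}$$

Otherwise there is a blow-up sequence with $v(0,0)=1$ and $Z(0,0)\ge b>0$. By (3.1), the unscaled curvature tends to infinity uniformly on each set $\{\varrho\le r\}$.

Let $R=(R_2^2+\varrho^2)^{1/2}$, with $R_2\ge1$ to be chosen. By Lemma 4.1,
$$\mathcal D(hR^4)\ge hR^4\big(cF^2-CF/R-C/R^2\big).$$
So there are $\delta_1,c_0>0$, independent of $\varepsilon$ and $R_2$, with the following property. Every positive multiple of $FhR^4$ satisfies the hypotheses on $z$ in Proposition 6.1 wherever $v\le\delta_1R$. We take $\varepsilon$ small enough for this $c_0$.

Take $R_0$ from Lemma 4.3, with $\Lambda=C\varepsilon^{-10}$. Using (3.1), choose $R_2$ so that $v\le\delta_1R_2$ on $\{\varrho\le R_0\}$. Then, for every $R_1$ and all large $j$,
$$v\le\delta_1R\quad\text{on }\{Z>0,\ \varrho\le R_1\}.$$

The function $Z/(hR^4)$ is at least $cb/R_2^4$ at the origin. On $\{\varrho=R_1\}$ it is at most
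$$C\varepsilon^{-10}v^{2+\gamma}/R^4\le C\varepsilon^{-10}/R_1 .$$
Choose $R_1$ large, and then $j$ large. The function attains a positive maximum $m$ over $\{\varrho\le R_1\}$ at a point with $\varrho<R_1$ and $v\le\delta_1R$. This contradicts Proposition 6.1 with $z=mFhR^4$, and proves (7.1).

**The exterior estimate.** Consider points at which $F\to\infty$, rescaled so that $F=1$. By (7.1), for every small $\varepsilon$,
$$\langle x-y,\nu\rangle\le C\varepsilon|x-y|^2+o(1)\quad\text{uniformly in }x\in\overline\Omega_t.\tag{7.2}$$
So every limit of the local sheets lies on the inner side of its tangent plane, and $\liminf\lambda_1\ge0$.

For small $\tau$ and $x\in M_t$ with $|x-y|\le\tau$, Corollary 3.2 and Taylor's theorem now give
$$\langle x-y,\nu\rangle\le(o(1)+C\tau)|x-y|^2.$$
For $|x-y|\ge\tau$ we use (7.2). As $\tau$ and $\varepsilon$ are arbitrary, we conclude, in scale-invariant form, that
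$$v\langle x-y,\nu\rangle\le o(1)|x-y|^2\quad\text{for all }x\in\overline\Omega_t,\ \text{ as }F\to\infty.\tag{7.3}$$
Where $F$ is bounded, we use the exterior balls of Theorem B. This proves the estimate in Theorem A.

**Convergence.** Take a blow-up sequence with $v(0,0)=1$, and put $P=-\alpha\nu(0,0)$. Then $B_\alpha(P)\subset\Omega_t$ for all $t\le0$. Apply (7.3) at each point with $x=P+\alpha\nu$. On any fixed set $\{\varrho\le r_1\}$, we find $\eta_j\to0$ such that
$$W:=v\big(\langle X-P,\nu\rangle-\tfrac\alpha2\big)+\eta_j\ge\tfrac\alpha2v.$$

By (2.1), $\mathcal DW\ge-2+c/v\ge0$ where $v\le\delta r$, for a small fixed $r$. At every point with $v\le\delta r$ and $\varrho\le r_1-r$, Lemma 3.3 therefore gives $W\ge\alpha\delta r/4$. Hence at such points
$$v\,|X-P|\ge\alpha\delta r/4-\eta_j.$$

Together with (3.1), this bounds $v$ above and below on compact sets. By Corollary 3.2, a subsequence converges smoothly to an embedded ancient solution. By (7.3), each limit region lies on one side of each of its tangent hyperplanes, so it is convex. ∎
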